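\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Cov}{\mathbf{Cov}}
\newcommand{\Ent}{\mathbf{Ent}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\one}[1]{\mathbf{1}\left[#1\right]}
\DeclareMathOperator{\conv}{conv}

\title{Talagrand's convex distance inequality for minimum spanning trees on all graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

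\begin{abstract}
We prove that the edge set of the random minimum spanning tree satisfies Talagrand's convex distance inequality with an absolute constant. The edge weights are i.i.d.\ and atomless, and the graph is arbitrary. For the indicator vector $X$ of the tree, we obtain:
\begin{itemize}
\item dimension-free subgaussian concentration for every convex Lipschitz function of $X$;
\item Chernoff bounds around the mean for monotone submodular functions of $X$;
\item the correlation bound $\sum_{e'\ne e}|\Cov(X_e,X_{e'})|\le 3\Var(X_e)$ for every edge $e$.
\end{itemize}
The same holds for the random greedy basis of every matroid.

The minimum spanning tree is not negatively correlated, so the theory of negative dependence does not apply to it. Our proof uses a basis-exchange Markov chain, which we call the \emph{wall dynamics}. With logistic weights, this chain dissipates entropy at a constant rate, while from every state it changes each coordinate at rate at most one. We also construct chains with these two properties for all windable distributions. These include the set of vertices covered by a random matching in any weighted graph.
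\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Talagrand's convex distance inequality is one of the main tools of concentration of measure. Let $E$ be a set of size $n$. We identify subsets of $E$ with vectors in $\{0,1\}^E$. The \emph{convex distance} from $x\in\{0,1\}^E$ to a nonempty set $A\subseteq\{0,1\}^E$ is
\[
d(x,A)\triangleq\min_{z\in\conv(A)}\|x-z\|_2 .
\]
By the minimax theorem, it equals $\max_{\alpha}\min_{y\in A}\sum_{e}\alpha_e\one{x_e\ne y_e}$, where $\alpha$ ranges over nonnegative unit vectors. A distribution $\mu$ over $\{0,1\}^E$ satisfies the \emph{convex distance inequality with constant $C$} if
\begin{equation}\label{eq:talagrand}
\forall\,\emptyset\ne A\subseteq\{0,1\}^E,\qquad \mu(A)\cdot\E_{X\sim\mu}\left[\exp\left(\frac{d(X,A)^2}{C}\right)\right]\le 1 .
\end{equation}
Talagrand~\cite{Tal88,Tal95} proved \eqref{eq:talagrand} for product distributions, with $C=4$. It implies that every convex $1$-Lipschitz function has fluctuations of constant order, however large $n$ is.

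Extensions to dependent variables have been obtained under weak dependence~\cite{Mar96,Sam00,Pau14}, and for highly symmetric distributions such as uniform permutations and slices of the cube~\cite{Tal95,SS22}. For random spanning trees and other strongly constrained objects, the usual source of concentration is \emph{negative dependence}, in particular the strong Rayleigh property~\cite{BBL09}. Pemantle and Peres~\cite{PP14} derived from it Gaussian concentration for functions that are Lipschitz in the Hamming distance. Modified log-Sobolev inequalities followed, for strongly Rayleigh measures~\cite{HS23} and for strongly log-concave ones~\cite{CGM21}. Adamczak and Polaczyk~\cite{AP21} isolated a \emph{stability} condition under which such an inequality implies \eqref{eq:talagrand}. They verified it, with $C=84$, for independent Bernoulli variables conditioned on their sum.

A basic random object that lies outside these theories is the \emph{random minimum spanning tree} (MST). Give the edges of a finite connected multigraph $G=(V,E)$ independent weights from one atomless distribution, and take the spanning tree of least total weight. Equivalently, run Kruskal's algorithm on a uniformly random ordering of the edges. Lyons, Peres and Schramm~\cite{LPS06} showed that two edges of this tree can be positively correlated. Its pairwise correlations have been studied only recently~\cite{TZ26,Gup26}. Answering a question of Lyons, Gupta~\cite{Gup26} proved that the probability of containing two given edges is at most an absolute constant times the product of their marginals. A bound of this type allows each of the $n^2$ covariances to be of constant order, so it does not give concentration.

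The tree is a function of independent weights, and changing one weight causes at most one exchange of edges. Bounded differences therefore give variance $O(n)$ for a $1$-Lipschitz function of the tree. The obstacle to doing better is that many edges may share the same replacement edge, which then depends on many weights at once. To our knowledge, no dimension-free bound on general graphs has been published even for the variance of a linear function $\sum_e a_eX_e$ with $\|a\|_2=1$. This leaves the following question.

\begin{question}\label{q:main}
Does the random minimum spanning tree satisfy the convex distance inequality with a constant that is independent of the graph?
\end{question}

The question concerns the \emph{edge set} of the tree. The total weight of the tree is a concave function of the independent weights, so Talagrand's theorem applies to it directly. The edge set is a discontinuous function of them.

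\subsection{Results for minimum spanning trees}

We answer Question~\ref{q:main} affirmatively, for all matroids. The \emph{random greedy basis} of a matroid on $E$ is its minimum-weight basis under i.i.d.\ atomless weights. The MST is the random greedy basis of a graphic matroid.

\begin{theorem}\label{thm:mst}
The random greedy basis of every matroid satisfies the convex distance inequality with constant $41$. In particular, so does the random minimum spanning tree of every finite connected multigraph.
\end{theorem}

The theorem and its proof give the following tail bounds.

\begin{corollary}\label{cor:tails}
Let $X\in\{0,1\}^E$ be the random greedy basis of a matroid, and let $t>0$.
\begin{enumerate}
\item If $f:\R^E\to\R$ is convex and $1$-Lipschitz for the Euclidean norm, and $M$ is a median of $f(X)$, then
\[
\Pr[|f(X)-M|\ge t]\le4\mathrm{e}^{-t^2/41}
\quad\text{and}\quad
\Pr[f(X)\ge\E f(X)+t]\le \mathrm{e}^{-t^2/16}.
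\]
\item If $f:\{0,1\}^E\to\R_{\ge0}$ is monotone and submodular with marginal values at most $1$, and $m=\E f(X)>0$, then
\[
\Pr[f(X)\ge m+t]\le\exp\left(-\frac{t^2}{8m+4t}\right)
\quad\text{and}\quad
\Pr[f(X)\le m-t]\le\exp\left(-\frac{t^2}{11m}\right).
\]
\end{enumerate}
\end{corollary}

For instance, the number of tree edges in any fixed edge set obeys a Chernoff bound around its mean.

For the uniform spanning tree, the laws conditioned on containing and on avoiding an edge can be coupled to differ by one exchange~\cite{FM92,PP14}. This property implies negative correlation, so it fails for the MST. We show that two exchanges suffice on average.

\begin{theorem}\label{thm:corr}
Let $X$ be the random greedy basis of a matroid, and let $e\in E$ satisfy $0<\Pr[X_e=1]<1$. There is a coupling $(Y,Y')$ of the laws of $X$ given $X_e=1$ and given $X_e=0$ with $\E|Y\sd Y'|\le4$. Moreover,
\[
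\sum_{e'\ne e}|\Cov(X_e,X_{e'})|\le3\Var(X_e),
\qquad\text{and}\qquad
\forall a\in\R^E,\quad\Var\Big(\sum_{j}a_jX_j\Big)\le4\sum_ja_j^2\Var(X_j).
\]
\end{theorem}

\begin{remark}
The free and wired minimal spanning forests of an infinite, connected, locally finite graph are weak limits of MSTs of finite multigraphs~\cite{LPS06}. Our constants do not depend on the graph. Hence both forests satisfy \eqref{eq:talagrand} with constant $41$ on every finite set of edges. They also satisfy the covariance bounds of Theorem~\ref{thm:corr}, so their edge correlations are absolutely summable.
\end{remark}

\subsection{Results for distributions with short exchanges}

The results above are cases of a theorem on randomly perturbed optimization problems.

\begin{definition}[exchange property]\label{def:exchange}
Let $\emptyset\ne\cF\subseteq\{0,1\}^E$ and let $\ell\ge1$ be an integer. A function $w:\cF\to\R$ has the \emph{$\ell$-exchange property} if for all distinct $x,y\in\cF$ there is a set $I\subseteq x\sd y$ with $1\le|I|\le\ell$ such that $x\sd I$ and $y\sd I$ belong to $\cF$ and
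\[
w(x\sd I)+w(y\sd I)\ge w(x)+w(y).
\]
\end{definition}

\begin{definition}[$\kappa$-logistic fields]\label{def:logistic}
Let $\kappa\ge1$. A random vector $h\in\R^E$ is \emph{$\kappa$-logistic} if its coordinates are independent, each $h_e$ has a distribution function $F_e$ with a continuous density $\rho_e$, and there is a number $b>0$ such that
\begin{equation}\label{eq:logistic}
\forall e\in E,\ t\in\R,\qquad \frac{\rho_e(t)}{b}\le F_e(t)\big(1-F_e(t)\big)\le\kappa\cdot\frac{\rho_e(t)}{b}.
\end{equation}
\end{definition}

Logistic variables, with $F_e(t)=(1+\mathrm{e}^{m_e-t})^{-1}$ and arbitrary locations $m_e$, satisfy \eqref{eq:logistic} with $\kappa=b=1$. Laplace variables with a common scale and arbitrary locations satisfy it with $\kappa=2$.

\begin{theorem}[main technical theorem]\label{thm:main}
Let $w:\cF\to\R$ have the $\ell$-exchange property and let $h$ be $\kappa$-logistic. Then the law of the almost surely unique maximizer
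\[
X=\mathop{\mathrm{argmax}}_{x\in\cF}\big(w(x)+\langle h,x\rangle\big)
\]
satisfies the convex distance inequality with constant $9.2\kappa\ell^2+2\ell$.
\end{theorem}

\begin{example}[valuated matroids]
Valuated matroids~\cite{DW92} have the $2$-exchange property by definition. So do $M^\natural$-concave functions on the cube~\cite{Mur03}, the class that contains the gross substitutes valuations. Under logistic perturbations, their maximizers satisfy \eqref{eq:talagrand} with constant $41$. For a uniform matroid this distribution is the Pareto sampling design~\cite{Ros97}.
\end{example}

\begin{remark}
Independence of the weights alone is not enough, even for uniform matroids. Let $m$ be even. Take $m^2$ elements with weights uniform on $[-2,-1]\cup[1,2]$, and a set $S$ of $m$ further elements with weights uniform on $[0,1]$. Let $X$ consist of the $m^2/2$ lightest elements, and let $N$ be the number of negative weights. If $N\ge m^2/2$, which has probability at least $1/2$, then $X\cap S=\emptyset$. If $N\le m^2/2-m$, which has probability bounded away from zero, then $S\subseteq X$. Testing \eqref{eq:talagrand} on $A=\{x:x\cap S=\emptyset\}$ gives $C=\Omega(m)=\Omega(\sqrt n)$.

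Some dependence on $\ell$ is also needed. For the uniform distribution on two points at Hamming distance $\ell$, inequality \eqref{eq:talagrand} forces $C\ge\ell/\log3$.
\end{remark}

There is a parallel result at positive temperature. The role of the exchange property is played by the following notion, which for $\ell=2$ is due to McQuillan~\cite{McQ13}.

\begin{definition}[windability]\label{def:windable}
For $x,y\in\{0,1\}^E$, let $\Pi_\ell(x\sd y)$ be the set of partitions of $x\sd y$ into nonempty blocks of size at most $\ell$. A distribution $\mu$ over $\{0,1\}^E$ is \emph{$\ell$-windable} if there are numbers $B(x,y,P)\ge0$, indexed by $x,y\in\{0,1\}^E$ and $P\in\Pi_\ell(x\sd y)$, such that
\[
\mu(x)\mu(y)=\sum_{P}B(x,y,P),\qquad\text{and}\qquad B(x,y,P)=B(x\sd I,y\sd I,P)\quad\text{for all }I\in P.
\]
\end{definition}

\begin{theorem}\label{thm:windable}
Every $\ell$-windable distribution satisfies the convex distance inequality with constant $9.2\ell^2+2\ell$.
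\end{theorem}

\begin{example}[monomer-dimer model]
In a finite graph with nonnegative edge weights $\lambda_{uv}$ and vertex weights $\eta_v$, choose a matching $N$ with probability proportional to $\prod_{uv\in N}\lambda_{uv}\prod_{v\text{ uncovered}}\eta_v$. Let $X$ be the set of covered vertices, and let $(N',X')$ be an independent copy of $(N,X)$. The paths of $N\sd N'$ pair up the vertices of $X\sd X'$. Let $B(x,y,P)$ be the probability that $X=x$, $X'=y$ and the pairing is $P$. Swapping $N$ and $N'$ along the path with endpoints $I$ is a weight-preserving involution. It keeps $P$ and replaces $(x,y)$ by $(x\sd I,y\sd I)$. So the law of $X$ is $2$-windable, and it satisfies \eqref{eq:talagrand} with constant $41$ for all degrees and weights.

On a bipartite graph with $\eta=0$ on one side and $\eta=1$ on the other, this covers the distribution $\mu(S)\propto\mathrm{per}(\Lambda_S)$ on $k$-sets of columns of any nonnegative $k\times n$ matrix $\Lambda$. When $\Lambda$ has rank one, $\mu$ is the conditioned Bernoulli distribution of~\cite{AP21}.
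\end{example}

\section{The Wall Dynamics and Outline of the Proofs}

\subsection{Stable chains}

We describe a reversible continuous-time Markov chain by its conductances. These form a symmetric function $c\ge0$ on pairs of distinct points of $\{0,1\}^E$, and the chain jumps from $x$ to $y$ at rate $c(x,y)/\mu(x)$. Sums written $\sum_{\{x,y\}}$ run over unordered pairs of distinct points. For $s,t>0$ put
\[
\Psi(s,t)\triangleq(s-t)(\log s-\log t).
\]
The next definition is the stability condition of Adamczak and Polaczyk~\cite{AP21}, with jumps of length up to $\ell$ allowed.

\begin{definition}[stable chain]\label{def:stable}
The conductances $c$ form an \emph{$(\ell,K)$-stable chain} for $\mu$ if:
\begin{itemize}
\item[(S1)] $c(x,y)>0$ only if $|x\sd y|\le\ell$;
\item[(S2)] $\sum_{y:\,y_e\ne x_e}c(x,y)\le\mu(x)$ for all $x\in\{0,1\}^E$ and $e\in E$;
\item[(S3)] $\Ent_\mu(g)\le K\sum_{\{x,y\}}c(x,y)\Psi(g(x),g(y))$ for all $g:\{0,1\}^E\to\R_{>0}$.
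\end{itemize}
\end{definition}

Condition (S3) is a modified log-Sobolev inequality. Condition (S2) says that each coordinate changes at rate at most one from \emph{every} state. For a chain on spanning trees, it limits the rate at which an edge enters the tree as well as the rate at which an edge leaves.

\begin{lemma}[concentration lemma]\label{lem:concentration}
If $\mu$ has an $(\ell,K)$-stable chain, then $\mu$ satisfies the convex distance inequality with constant $9.2K\ell+2\ell$.
\end{lemma}

An implication of this form was proved in~\cite{AP21}, following the entropy-method proof of Talagrand's inequality in~\cite{BLM09}. Section~\ref{sec:concentration} gives a proof in our setting, with explicit constants. Our main task is to construct the chain.

\subsection{The wall dynamics}\label{sec:wall-def}

Let $w,h,X$ be as in Theorem~\ref{thm:main}, and let $\mu$ be the law of $X$. The space $\R^E$ of fields is divided into polyhedral cells according to which $x\in\cF$ is the maximizer, and $\mu(x)$ is the probability of the cell of $x$. For distinct $x,y\in\cF$, define the \emph{wall}
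\[
W_{xy}\triangleq\big\{u\in\R^E:\text{ the set of maximizers of }w+\langle u,\cdot\rangle\text{ on }\cF\text{ is exactly }\{x,y\}\big\}.
\]
It is a relatively open, possibly empty, subset of the hyperplane $\langle u,x-y\rangle=w(y)-w(x)$.

\begin{definition}[wall dynamics]
The \emph{wall dynamics} has conductances
\begin{equation}\label{eq:wall}
c(x,y)\triangleq\frac{1}{b\,\|x-y\|_2}\int_{W_{xy}}\prod_{j\in E}\rho_j(u_j)\,\mathrm{d}S(u),
\end{equation}
where $\mathrm{d}S$ is surface measure on the hyperplane and $b$ is the number in \eqref{eq:logistic}. We set $c(x,y)=0$ unless $x,y\in\cF$.
\end{definition}

\begin{lemma}[stability lemma]\label{lem:wall-stable}
The wall dynamics is an $(\ell,\kappa\ell)$-stable chain for $\mu$.
\end{lemma}

We explain the idea for spanning trees with logistic weights. Resampling the weight of an edge $e$ either does nothing or exchanges $e$ with a partner $e'$. Tensorization of entropy gives a modified log-Sobolev inequality for the chain that resamples each weight at rate one. An edge \emph{initiates} exchanges at rate at most one. The difficulty is to bound the rate at which it is drawn into exchanges initiated by other edges.

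Let $\tau_e$ be the threshold that the weight of $e$ must cross. Resampling produces a crossing in a given direction with probability $F_e(\tau_e)(1-F_e(\tau_e))$. For the logistic law this equals the density $\rho_e(\tau_e)$. So the flow from $x$ to $y$ initiated by $e$ is the integral \eqref{eq:wall} over the wall $W_{xy}$. That integral is the same whether we regard $e$ or $e'$ as the initiator. Every exchange into which $e'$ is drawn can therefore be charged to an equally likely exchange that $e'$ initiates, from the same tree $x$.

The same symmetry controls the effect of conditioning on one coordinate.

\begin{lemma}[correlation lemma]\label{lem:correlation}
Let $g:\{0,1\}^E\to\R$ satisfy $|g(x)-g(y)|\le|x\sd y|$ for all $x,y$. Then for every $e\in E$,
\[
|\Cov(X_e,g(X))|\le\kappa\ell^2\,\Var(X_e).
\]
\end{lemma}

\subsection{Stable chains from windings}

A winding supplies a single symmetric flow that couples the two conditional laws of every coordinate at once. We average these flows over random pinnings.

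\begin{lemma}[winding lemma]\label{lem:winding}
Every $\ell$-windable distribution has an $(\ell,\ell)$-stable chain.
\end{lemma}

\subsection{Wrapping up}

Theorem~\ref{thm:main} follows from Lemmas~\ref{lem:wall-stable} and~\ref{lem:concentration}. Theorem~\ref{thm:windable} follows from Lemmas~\ref{lem:winding} and~\ref{lem:concentration}.

\begin{proof}[Proof of Theorem~\ref{thm:mst}]
Let $\cF$ be the set of bases and let $w=0$. By the symmetric exchange property~\cite{Bru69}, for bases $x,y$ and $i\in x\setminus y$ there is $j\in y\setminus x$ such that $x\sd\{i,j\}$ and $y\sd\{i,j\}$ are both bases. So $w$ has the $2$-exchange property.

The optimal basis depends only on the order of the weights, and this order is uniform for every atomless law. The random greedy basis therefore has the law of $\mathrm{argmax}_{x\in\cF}\langle h,x\rangle$, where the $h_e$ are i.i.d.\ standard logistic. Theorem~\ref{thm:main} with $\ell=2$ and $\kappa=1$ gives the constant $40.8$.
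\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
For every $g$ we have
\[
\Cov(X_e,g(X))=\Var(X_e)\big(\E[g(X)\mid X_e=1]-\E[g(X)\mid X_e=0]\big).
\]
By Lemma~\ref{lem:correlation} with $\ell=2$ and $\kappa=1$, the two conditional means differ by at most $4$ whenever $g$ is $1$-Lipschitz in the Hamming distance. Kantorovich duality gives the coupling.

Taking $g(x)=\sum_j\mathrm{sgn}(\Cov(X_e,X_j))\,x_j$ gives $\sum_j|\Cov(X_e,X_j)|\le4\Var(X_e)$, and the term $j=e$ equals $\Var(X_e)$. The last claim follows from these row sums and $|a_ia_j|\le(a_i^2+a_j^2)/2$.
\end{proof}

\subsection{Related work and open problems}

The closest work is~\cite{AP21}, from which we take the notion of stability and its use in proving \eqref{eq:talagrand}. The construction of a Markov chain by averaging couplings of conditional laws is due to Hermon and Salez~\cite{HS23}. It was applied to conditioned Bernoulli variables in~\cite{AP21}, and Section~\ref{sec:winding} follows the same scheme. The path-swapping argument for matchings is classical~\cite{HL72,JS89}.

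Wall integrals such as \eqref{eq:wall} are familiar as the Hessian entries of the dual functional in semi-discrete optimal transport~\cite{KMT19}. Bounds on such Hessians in terms of the hazard rate of the noise appear in the analysis of perturbed-leader algorithms~\cite{ALT15}. Our contribution is to identify these integrals with the resampling flow, and to deduce from this a stable chain.

Our results do not decide whether \emph{all} strongly Rayleigh measures, or the \emph{uniform} distribution on the bases of every matroid, satisfy \eqref{eq:talagrand} with an absolute constant. We also leave open the correct dependence on $\ell$ in Theorems~\ref{thm:main} and~\ref{thm:windable}, which lies between $\ell$ and $\ell^2$.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects the facts on entropy that we use. Lemma~\ref{lem:wall-stable} is proved in Section~\ref{sec:wall} and Lemma~\ref{lem:correlation} in Section~\ref{sec:correlation}. Lemma~\ref{lem:concentration} and Corollary~\ref{cor:tails} are proved in Section~\ref{sec:concentration}. Lemma~\ref{lem:winding} is proved in Section~\ref{sec:winding}.

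\section{Preliminaries}\label{sec:prelim}

Logarithms are natural. For a positive random variable $Z$ taking finitely many values, let
\[
\Ent(Z)\triangleq\E[Z\log Z]-\E[Z]\log\E[Z].
\]
We write $\Ent_\mu(g)$ for $\Ent(g(X))$ with $X\sim\mu$. Conditional entropy is defined in the same way, with conditional expectations. For a vector $h$, we write $h_{-e}=(h_j)_{j\ne e}$.

\begin{fact}[{tensorization, \cite[Theorem 4.10]{BLM13}}]\label{fact:tensor}
If $Z$ is a function of independent random variables $(h_e)_{e\in E}$, then $\Ent(Z)\le\sum_e\E[\Ent(Z\mid h_{-e})]$.
\end{fact}

\begin{fact}\label{fact:two-point}
If $Z$ equals $s$ with probability $q$ and $t$ with probability $1-q$, then $\Ent(Z)\le q(1-q)\Psi(s,t)$. The function $\Psi$ is jointly convex on $\R_{>0}^2$.
\end{fact}

\begin{proof}
By Jensen's inequality, $\Ent(Z)\le\Cov(Z,\log Z)=q(1-q)\Psi(s,t)$. Also $\Psi(s,t)=s\log(s/t)+t\log(t/s)$, and both terms are jointly convex.
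\end{proof}

\section{Stability of the Wall Dynamics}\label{sec:wall}

In this section we prove Lemma~\ref{lem:wall-stable}. Suppose a coordinate $e$ is constant on $\cF$. Then $X$ does not depend on $h_e$, no two points of $\cF$ differ at $e$, and the variable $u_e$ integrates out of \eqref{eq:wall}. We may delete such coordinates. So, here and in Section~\ref{sec:correlation}, we assume that every coordinate takes both values on $\cF$.

\subsection{Walls and thresholds}

\begin{lemma}\label{lem:short}
If $W_{xy}\ne\emptyset$, then $|x\sd y|\le\ell$.
\end{lemma}

\begin{proof}
Let $u\in W_{xy}$ and let $I$ be as in Definition~\ref{def:exchange}. Since $I\subseteq x\sd y$, the vectors $x\sd I$ and $y\sd I$ have sum $x+y$. Their values under $w+\langle u,\cdot\rangle$ therefore add up to at least twice the maximum, so both are maximizers. As $x\sd I\ne x$, we must have $x\sd I=y$.
\end{proof}

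Fix $e\in E$. For $s\in\{0,1\}$ define the following functions of $h_{-e}$:
\[
M^{e,s}\triangleq\max_{x\in\cF:\,x_e=s}\Big(w(x)+\sum_{j\ne e}h_jx_j\Big),\qquad \tau_e\triangleq M^{e,0}-M^{e,1}.
\]
Two distinct points that agree at $e$ differ at some other coordinate. So, for Lebesgue-almost every $h_{-e}$, each of the two maxima is attained at a unique point, which we call $X^{e,s}$. We call such $h_{-e}$ \emph{generic}. For generic $h_{-e}$,
\begin{equation}\label{eq:threshold}
X=\begin{cases}X^{e,1}&\text{if }h_e>\tau_e,\\ X^{e,0}&\text{if }h_e<\tau_e,\end{cases}
\end{equation}
and at $h_e=\tau_e$ the set of maximizers is exactly $\{X^{e,0},X^{e,1}\}$. By Lemma~\ref{lem:short},
\begin{equation}\label{eq:one-exchange}
|X^{e,0}\sd X^{e,1}|\le\ell .
\end{equation}
Put
\[
q_e\triangleq\Pr[X_e=1\mid h_{-e}]=1-F_e(\tau_e).
\]
For $x,y\in\cF$ with $e\in x\sd y$, define the \emph{flow initiated by $e$} as
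\[
c_e(x,y)\triangleq\E\Big[q_e(1-q_e)\,\one{\{X^{e,0},X^{e,1}\}=\{x,y\}}\Big].
\]

\subsection{Comparing the initiators}

The key step is that $c_e(x,y)$ depends on the initiator $e$ by at most a factor $\kappa$.

\begin{lemma}\label{lem:symmetry}
For all $x,y\in\cF$ and all $e\in x\sd y$,
\[
c(x,y)\le c_e(x,y)\le\kappa\,c(x,y).
\]
\end{lemma}

\begin{proof}
The hyperplane containing $W_{xy}$ has normal vector $x-y$, whose $e$-th entry is $\pm1$. It is thus the graph of an affine function of $u_{-e}$, with surface element $\mathrm{d}S=\|x-y\|_2\,\mathrm{d}u_{-e}$.

Say $x_e=1$ and $y_e=0$. A point $u$ lies in $W_{xy}$ if and only if three conditions hold: $x$ is the unique maximizer among the points with $e$-th coordinate $1$, $y$ is the unique maximizer among those with $e$-th coordinate $0$, and their values are equal. The first two say that $u_{-e}$ is generic with $X^{e,1}=x$ and $X^{e,0}=y$. The third says that $u_e=\tau_e(u_{-e})$. Substituting in \eqref{eq:wall},
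\begin{align*}
c(x,y)&=\frac1b\int_{\R^{E\setminus\{e\}}}\one{\{X^{e,0},X^{e,1}\}=\{x,y\}}\,\rho_e(\tau_e)\prod_{j\ne e}\rho_j(u_j)\,\mathrm{d}u_{-e}\\
&=\E\left[\frac{\rho_e(\tau_e)}{b}\,\one{\{X^{e,0},X^{e,1}\}=\{x,y\}}\right].
\end{align*}
Since $q_e(1-q_e)=F_e(\tau_e)(1-F_e(\tau_e))$, the lemma follows from \eqref{eq:logistic}.
\end{proof}

Lemmas~\ref{lem:short} and~\ref{lem:symmetry} together give, for all distinct $x,y\in\cF$,
\begin{equation}\label{eq:all-initiators}
\sum_{j\in x\sd y}c_j(x,y)\le\kappa\ell\,c(x,y).
\end{equation}

\subsection{Verifying stability (proof of Lemma~\ref{lem:wall-stable})}

The conductances \eqref{eq:wall} are symmetric, and (S1) follows from Lemma~\ref{lem:short}.

For (S2), fix $x\in\cF$ and $e\in E$, and let $s=x_e$. The events $\{X^{e,0},X^{e,1}\}=\{x,y\}$, for $y_e\ne x_e$, partition the event $X^{e,s}=x$. Also $q_e(1-q_e)\le\Pr[X_e=s\mid h_{-e}]$. By Lemma~\ref{lem:symmetry},
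\begin{align*}
\sum_{y:\,y_e\ne x_e}c(x,y)\le\sum_{y:\,y_e\ne x_e}c_e(x,y)
&=\E\big[q_e(1-q_e)\one{X^{e,s}=x}\big]\\
&\le\E\big[\Pr[X_e=s\mid h_{-e}]\,\one{X^{e,s}=x}\big]=\mu(x),
\end{align*}
where the last equality is due to \eqref{eq:threshold}.

For (S3), let $g>0$. Given $h_{-e}$, the variable $g(X)$ equals $g(X^{e,1})$ with probability $q_e$ and $g(X^{e,0})$ otherwise. By Facts~\ref{fact:tensor} and~\ref{fact:two-point}, and then by \eqref{eq:all-initiators},
\begin{align*}
\Ent_\mu(g)&\le\sum_{e\in E}\E\big[q_e(1-q_e)\,\Psi(g(X^{e,0}),g(X^{e,1}))\big]\\
&=\sum_{\{x,y\}}\sum_{e\in x\sd y}c_e(x,y)\,\Psi(g(x),g(y))
\le\kappa\ell\sum_{\{x,y\}}c(x,y)\,\Psi(g(x),g(y)).
\end{align*}
This proves Lemma~\ref{lem:wall-stable}. \qed

\section{Correlations of the Maximizer}\label{sec:correlation}

In this section we prove Lemma~\ref{lem:correlation}. We first show that the total influence of all the weights on one coordinate is bounded.

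\begin{lemma}\label{lem:influence}
For every $e\in E$, we have $\sum_{j\in E}\E\big|X_e-\E[X_e\mid h_{-j}]\big|\le2\kappa\ell\,\Var(X_e)$.
\end{lemma}

\begin{proof}
By \eqref{eq:threshold}, given $h_{-j}$ the bit $X_e$ is constant unless $e\in X^{j,0}\sd X^{j,1}$. In that case its mean absolute deviation is $2q_j(1-q_j)$. So the left-hand side equals
\[
2\sum_{\{x,y\}:\,e\in x\sd y}\ \sum_{j\in x\sd y}c_j(x,y).
\]
By \eqref{eq:all-initiators} and Lemma~\ref{lem:symmetry}, this is at most
\[
2\kappa\ell\sum_{\{x,y\}:\,e\in x\sd y}c_e(x,y)=2\kappa\ell\,\E[q_e(1-q_e)]=2\kappa\ell\,\E[\Var(X_e\mid h_{-e})]\le2\kappa\ell\,\Var(X_e).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:correlation}]
Order $E$ arbitrarily. For a bounded function $Z$ of $h$, let
\[
D_jZ\triangleq\E[Z\mid h_{\le j}]-\E[Z\mid h_{<j}].
\]
By independence, $D_jZ=\E\big[Z-\E[Z\mid h_{-j}]\,\big|\,h_{\le j}\big]$. Hence $\E|D_jX_e|\le\E|X_e-\E[X_e\mid h_{-j}]|$.

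By \eqref{eq:threshold} and \eqref{eq:one-exchange}, changing $h_j$ alone changes $g(X)$ by at most $\ell$, outside a null set. So, given $h_{<j}$, the variable $D_jg(X)$ lies almost surely in an interval of length $\ell$. Since $\E[D_jX_e\mid h_{<j}]=0$, we may subtract the midpoint of that interval, which gives
\[
\big|\E[D_jX_e\cdot D_jg(X)]\big|\le\frac\ell2\,\E|D_jX_e|.
\]
Martingale differences are orthogonal, so Lemma~\ref{lem:influence} yields
\[
|\Cov(X_e,g(X))|=\Big|\sum_j\E[D_jX_e\cdot D_jg(X)]\Big|\le\frac\ell2\cdot2\kappa\ell\,\Var(X_e).\qedhere
\]
\end{proof}

\section{Concentration from Stability}\label{sec:concentration}

Throughout this section, $c$ is an $(\ell,K)$-stable chain for $\mu$, and expectations are taken under $\mu$. By (S2) and symmetry, $c(x,y)>0$ only if both $x$ and $y$ lie in the support of $\mu$. For $x$ in the support, define
\[
\Gamma_+f(x)\triangleq\sum_y\frac{c(x,y)}{\mu(x)}\big(f(x)-f(y)\big)_+^2 .
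\]

\subsection{Entropy bounds}

Let $\lambda>0$ and $\delta=f(x)-f(y)\ge0$. Then
\begin{align}
\Psi(\mathrm{e}^{\lambda f(x)},\mathrm{e}^{\lambda f(y)})&=\lambda\delta(1-\mathrm{e}^{-\lambda\delta})\,\mathrm{e}^{\lambda f(x)}\le\lambda^2\delta^2\,\mathrm{e}^{\lambda f(x)},\label{eq:psi-up}\\
\Psi(\mathrm{e}^{-\lambda f(x)},\mathrm{e}^{-\lambda f(y)})&=\lambda\delta(\mathrm{e}^{\lambda\delta}-1)\,\mathrm{e}^{-\lambda f(x)}\le1.3\lambda^2\delta^2\,\mathrm{e}^{-\lambda f(x)}\qquad\text{if }\lambda\delta\le1/2.\label{eq:psi-down}
\end{align}
The second line uses $\mathrm{e}^s-1\le1.3s$ for $0\le s\le1/2$. Assign each pair in (S3) to its endpoint with the larger value of $f$. Then \eqref{eq:psi-up} gives, for every $f$,
\begin{equation}\label{eq:ent-up}
\Ent(\mathrm{e}^{\lambda f})\le K\lambda^2\,\E[\mathrm{e}^{\lambda f}\,\Gamma_+f].
\end{equation}

\begin{lemma}\label{lem:convex}
If $f:\R^E\to\R$ is convex and $v$ is a subgradient of $f$ at $x$, then $\Gamma_+f(x)\le\ell\|v\|_2^2$.
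\end{lemma}

\begin{proof}
We have $f(x)-f(y)\le\langle v,x-y\rangle$. If $c(x,y)>0$, then (S1) and the Cauchy--Schwarz inequality give $(f(x)-f(y))_+^2\le\ell\sum_{e\in x\sd y}v_e^2$. Sum over $y$ and apply (S2) to each $e$.
\end{proof}

\begin{lemma}\label{lem:self-bounding}
Let $f\ge0$ and $\gamma,L>0$. Suppose that $\Gamma_+f\le\gamma f$, and that $|f(x)-f(y)|\le L$ whenever $c(x,y)>0$. Then
\begin{align}
\log\E[\mathrm{e}^{\lambda f}]&\le\frac{\lambda\E f}{1-K\gamma\lambda}&&\text{for }0<\lambda<\frac1{K\gamma},\label{eq:mgf-up}\\
\log\E[\mathrm{e}^{-\lambda f}]&\le-\frac{\lambda\E f}{1+1.3K\gamma\lambda}&&\text{for }0<\lambda\le\frac1{2L}.\label{eq:mgf-down}
\end{align}
\end{lemma}

\begin{proof}
Let $\psi(\lambda)=\log\E[\mathrm{e}^{\lambda f}]$. By \eqref{eq:ent-up},
\[
\left(\frac{\psi(\lambda)}\lambda\right)'=\frac{\Ent(\mathrm{e}^{\lambda f})}{\lambda^2\,\E[\mathrm{e}^{\lambda f}]}\le K\gamma\,\psi'(\lambda).
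\]
Integrating from $0$ gives $\psi(\lambda)/\lambda-\E f\le K\gamma\psi(\lambda)$, which is \eqref{eq:mgf-up}.

Let $\chi(\lambda)=\log\E[\mathrm{e}^{-\lambda f}]$. For $\lambda\le1/(2L)$, (S3) and \eqref{eq:psi-down} give $\Ent(\mathrm{e}^{-\lambda f})\le1.3K\gamma\lambda^2\,\E[f\mathrm{e}^{-\lambda f}]$. Hence $(\chi(\lambda)/\lambda)'\le-1.3K\gamma\chi'(\lambda)$. Integrating from $0$ gives $\chi(\lambda)/\lambda+\E f\le-1.3K\gamma\chi(\lambda)$, which is \eqref{eq:mgf-down}.
\end{proof}

\subsection{The convex distance inequality (proof of Lemma~\ref{lem:concentration})}

We may assume $\mu(A)>0$. Let $z(x)$ be the point of $\conv(A)$ nearest to $x\in\R^E$, and let $f(x)=\|x-z(x)\|_2^2$. This function is convex with gradient $2(x-z(x))$, so Lemma~\ref{lem:convex} gives $\Gamma_+f\le4\ell f$. Since $z(x)\in[0,1]^E$, for $x,y\in\{0,1\}^E$ we have
\[
f(y)\le\|y-z(x)\|_2^2\le f(x)+|x\sd y|.
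\]
Thus Lemma~\ref{lem:self-bounding} applies with $\gamma=4\ell$ and $L=\ell$.

The function $f$ vanishes on $A$. So \eqref{eq:mgf-down} with $\lambda=1/(2\ell)$ gives
\[
\log\mu(A)\le\log\E[\mathrm{e}^{-f/(2\ell)}]\le-\frac{\E f}{2\ell+5.2K\ell}.
\]
Let $C=9.2K\ell+2\ell$. Then \eqref{eq:mgf-up} with $\lambda=1/C$ gives
\[
\log\E[\mathrm{e}^{f/C}]\le\frac{\E f}{C-4K\ell}=\frac{\E f}{2\ell+5.2K\ell}.
\]
Adding the two inequalities proves \eqref{eq:talagrand}. \qed

\subsection{Tail bounds for greedy bases (proof of Corollary~\ref{cor:tails})}

Here $c$ is the wall dynamics for logistic weights, so $\ell=K=2$. Every jump replaces one element of a basis by another.

\emph{Convex functions.} For $A=\{x\in\{0,1\}^E:f(x)\le s\}\ne\emptyset$, convexity gives $f\le s$ on $\conv(A)$. Hence $f(x)\le s+d(x,A)$. By Theorem~\ref{thm:mst} and Markov's inequality,
\[
\Pr[f(X)\le s]\cdot\Pr[f(X)\ge s+t]\le \mathrm{e}^{-t^2/41}.
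\]
The choices $s=M$ and $s=M-t$ give the first bound.

By Lemma~\ref{lem:convex}, $\Gamma_+f\le2$. With $\psi(\lambda)=\log\E[\mathrm{e}^{\lambda f}]$, inequality \eqref{eq:ent-up} gives $(\psi(\lambda)/\lambda)'\le4$, so $\psi(\lambda)\le\lambda\E f+4\lambda^2$. Markov's inequality with $\lambda=t/8$ gives the second bound.

\emph{Submodular functions.} For $i\in x$, let $\delta_i(x)=f(x)-f(x\setminus\{i\})\in[0,1]$. Submodularity gives $\sum_{i\in x}\delta_i(x)\le f(x)-f(\emptyset)\le f(x)$. If a jump from $x$ to $y$ removes $i$, then $f(x)-f(y)\le\delta_i(x)$ by monotonicity. By (S2),
\[
\Gamma_+f(x)\le\sum_{i\in x}\delta_i(x)^2\le f(x).
\]
So Lemma~\ref{lem:self-bounding} applies with $\gamma=L=1$. For $0<\lambda<1/2$ it gives
\[
\log\E[\mathrm{e}^{\lambda(f-m)}]\le\frac{2\lambda^2m}{1-2\lambda},\qquad\log\E[\mathrm{e}^{-\lambda(f-m)}]\le2.6\lambda^2m .
\]
For the upper tail, apply Markov's inequality with $\lambda=t/(4m+2t)$. For the lower tail we may assume $t\le m$, and $\lambda=t/(5.2m)$ gives the bound $\exp(-t^2/(10.4m))$. \qed

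\section{Stable Chains for Windable Distributions}\label{sec:winding}

In this section we prove Lemma~\ref{lem:winding}.

\subsection{One flow that couples every coordinate}

\begin{lemma}\label{lem:one-step}
Let $\nu$ be an $\ell$-windable distribution over $\{0,1\}^E$. There are symmetric conductances $c^\nu$ satisfying \textup{(S1)} such that, for all $x$ and $e$,
\begin{equation}\label{eq:marginal}
\sum_{x':\,x'_e\ne x_e}c^\nu(x,x')=\nu(x)\cdot\Pr_{Y\sim\nu}[Y_e\ne x_e].
\end{equation}
Moreover, for $X\sim\nu$ and all $g>0$,
\begin{equation}\label{eq:one-step}
\sum_{e\in E}\Ent\big(\E[g(X)\mid X_e]\big)\le\ell\sum_{\{x,x'\}}c^\nu(x,x')\,\Psi(g(x),g(x')).
\end{equation}
\end{lemma}

\begin{proof}
Let $B$ be as in Definition~\ref{def:windable}. For $x\ne x'$, put $I=x\sd x'$ and
\[
c^\nu(x,x')\triangleq\sum_{y}\ \sum_{P\in\Pi_\ell(x\sd y):\,I\in P}B(x,y,P).
\]
This vanishes unless $|I|\le\ell$. The substitution $y\mapsto y\sd I$ shows that $c^\nu(x,x')=c^\nu(x',x)$. A partition $P$ of $x\sd y$ has exactly one block containing $e$ if $y_e\ne x_e$, and none otherwise. So the left-hand side of \eqref{eq:marginal} equals $\sum_{y:\,y_e\ne x_e}\nu(x)\nu(y)$, as claimed.

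Fix $e$ with $p=\Pr[X_e=1]\in(0,1)$. The other coordinates contribute nothing to the left-hand side of \eqref{eq:one-step}. By \eqref{eq:marginal} and symmetry, the numbers $c^\nu(x,x')/(p(1-p))$, for $x_e=1$ and $x'_e=0$, form a coupling of the laws of $X$ given $X_e=1$ and given $X_e=0$. Both parts of Fact~\ref{fact:two-point} now give
\begin{align*}
\Ent\big(\E[g(X)\mid X_e]\big)&\le p(1-p)\,\Psi\big(\E[g(X)\mid X_e=1],\E[g(X)\mid X_e=0]\big)\\
&\le\sum_{\{x,x'\}:\,e\in x\sd x'}c^\nu(x,x')\,\Psi(g(x),g(x')).
\end{align*}
When we sum over $e$, each pair is counted at most $\ell$ times.
\end{proof}

\subsection{Averaging over pinnings (proof of Lemma~\ref{lem:winding})}

Let $\mu$ be $\ell$-windable. For $U\subseteq E$ and a configuration $\omega$ on $E\setminus U$ with probability $\mu(\omega)>0$, let $\mu^\omega$ be $\mu$ conditioned on $\omega$. If $x$ and $y$ both agree with $\omega$, then $x\sd y\subseteq U$, so $x\sd I$ and $y\sd I$ also agree with $\omega$ for every $I\subseteq x\sd y$. Restricting $B$ to such pairs and dividing by $\mu(\omega)^2$ therefore shows that $\mu^\omega$ is $\ell$-windable. Define
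\[
c(x,y)\triangleq\sum_{m=1}^n\frac1m\,\E_{|U|=m}\Big[\sum_{\omega}\mu(\omega)\,c^{\mu^\omega}(x,y)\Big],
\]
where $U$ is a uniformly random $m$-subset of $E$. These conductances are symmetric and satisfy (S1).

For (S2), apply \eqref{eq:marginal} to $\mu^\omega$. Its right-hand side is at most $\mu^\omega(x)$, and it vanishes if $e\notin U$. Since $\sum_\omega\mu(\omega)\mu^\omega(x)=\mu(x)$,
\[
\sum_{y:\,y_e\ne x_e}c(x,y)\le\mu(x)\sum_{m=1}^n\frac1m\,\Pr_{|U|=m}[e\in U]=\mu(x)\sum_{m=1}^n\frac1m\cdot\frac mn=\mu(x).
\]

For (S3), reveal the coordinates of $X\sim\mu$ in a uniformly random order. When $m$ coordinates remain, they form a uniform $m$-set $U$, and the next one is uniform in $U$. The chain rule for entropy gives
\[
\Ent_\mu(g)=\sum_{m=1}^n\frac1m\,\E_{|U|=m}\Big[\sum_\omega\mu(\omega)\sum_{e\in U}\Ent_{\mu^\omega}\big(\E_{\mu^\omega}[g\mid X_e]\big)\Big].
\]
By \eqref{eq:one-step} applied to each $\mu^\omega$, the right-hand side is at most $\ell\sum_{\{x,y\}}c(x,y)\Psi(g(x),g(y))$. So $c$ is an $(\ell,\ell)$-stable chain for $\mu$. \qed

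\end{document}
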